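\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\sinc{\operatorname{sinc}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\BN{\mathbf N}
\newcommand\CK{\mathcal K}
\newcommand\CE{\mathcal E}
\newcommand\CM{\mathcal M}
\newcommand\CQ{\mathcal Q}
\newcommand\CR{\mathcal R}
\newcommand\sa{\mathsf a}
\newcommand\sJ{\mathsf J}
\newcommand\sE{\mathsf E}
\newcommand\fm{\mathfrak m}
\newcommand\bxi{\boldsymbol\xi}
\newcommand\eps{\varepsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

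\begin{document}

\title[CLT for orthogonal polynomials with general coefficients]{Central Limit Theorem for all real roots of random orthogonal polynomials with general coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the asymptotic variance of the number of real roots of random orthogonal polynomials, and prove a central limit theorem, for iid coefficients with a finite fourth moment. The coefficients may be discrete and asymmetric, and the roots may be counted on the whole real line. The measure is doubling with an almost everywhere positive density, and no bound on the orthonormal polynomials is assumed. We also show that the moment exponent four is optimal, and that the variance can be almost quadratic without the doubling condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finite positive measure on $\R$ whose support $\CK$ is compact and infinite, and let $p_j(x)=\gamma_jx^j+\cdots$, $\gamma_j>0$, be its orthonormal polynomials. We study
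$$H_n(x)=\sum_{j=0}^n\xi_jp_j(x),$$
where the $\xi_j$ are independent copies of a real random variable $\xi$ with $\E\xi=0$ and $\E\xi^2=1$. Write $N_n(I)$ for the number of roots of $H_n$ in an interval $I$, counted with multiplicity, with $N_n(I)=0$ if $H_n\equiv0$.

We assume that $\CK$ has positive capacity and that $\mu$ is regular, meaning that $\gamma_n^{1/n}\to1/\operatorname{cap}(\CK)$. The equilibrium measure of $\CK$ is denoted by $\nu$, and its density in the interior of $\CK$ by $\omega$.

The mean of $N_n$ is well understood. For Gaussian coefficients, Das \cite{Das} found the leading term $n/\sqrt3$ for Legendre polynomials. Lubinsky, Pritsker and Xie \cite{LPX} extended this to general weights, and Do, O.~Nguyen and Vu \cite{DNV} to non-Gaussian coefficients. The basic results on fluctuations are due to Lubinsky and Pritsker for the variance, and to Do, H.~Nguyen, O.~Nguyen and Pritsker for the limit law.

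\begin{theorem}[Gaussian coefficients in the bulk \cite{LP,DNNP}]\label{thm:old}
Let $\xi$ be Gaussian. Suppose that $\mu$ is absolutely continuous on $[a',b']$ with a positive continuous density, and that $\sup_n\|p_n\|_{L^\infty[a',b']}<\infty$. Then for $I=[a,b]\subset(a',b')$,
$$\frac{\Var N_n(I)}n\to c_G\,\nu(I),\qquad \frac{N_n(I)-\E N_n(I)}{\sqrt{\Var N_n(I)}}\xrightarrow{d}\BN(0,1),$$
where $c_G>0$ is an absolute constant.
\end{theorem}

Gass \cite{Gass} later found the asymptotics of all cumulants under the same hypotheses. For stationary Gaussian trigonometric polynomials, where the CLT goes back to \cite{GW,AL}, a rate of convergence was obtained in \cite{HSW}. Two questions were raised in \cite{DNNP}: to include the edges, and to allow non-Gaussian coefficients.

For non-Gaussian coefficients, central limit theorems are known for Kac-type polynomials \cite{Mas,NV,DNO} and, by recent work of Aguirre and H.~Nguyen \cite{AN}, for Weyl polynomials. The latter proof uses the fact that distant roots essentially depend on disjoint sets of coefficients, which is not so for orthogonal polynomials. For trigonometric polynomials the variance was computed in \cite{BCP,DNN}, and it depends on $\E\xi^4$. Angst and Poly \cite{AP2} proved a CLT for certain continuous functionals of that model, which do not include the number of roots. Asymptotic normality of $N_n(\R)$ for orthogonal ensembles with subgaussian coefficients is part of \cite[Conjecture 1.2]{AN}, where it is also suggested that $2+\eps$ moments might suffice.

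We treat both questions of \cite{DNNP} at once. Recall that $\mu$ is \emph{doubling} on a compact interval $A$ if $\mu(A\cap2B)\le C\mu(B)$ for all intervals $B\subset A$, where $2B$ is the concentric interval of twice the length. Let $\mu'$ be the density of the absolutely continuous part of $\mu$.

Call a closed interval $I$, bounded or not, \emph{admissible} if $\nu(I)>0$ and $I$ lies in the interior of a closed interval $I'$ with the following property: $\CK\cap I'$ is a finite union of disjoint nondegenerate intervals, on each of which $\mu$ is doubling and $\mu'>0$ almost everywhere. The choice $I=I'=\R$ is allowed. Put
$$\Lambda_n(I)=\frac1{12n}\sum_{j=0}^n\Big(\frac{3j^2}{n^2}-1\Big)^2\Big(\int_Ip_j^2\,d\mu\Big)^2.$$

\begin{theorem}[Variance and Central Limit Theorem, main result]\label{thm:CLT}
Let $I$ be admissible and let $m_4=\E\xi^4<\infty$. Then
\begin{equation}\label{eqn:var}
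\frac{\Var N_n(I)}n=c_G\,\nu(I)+(m_4-3)\Lambda_n(I)+o(1).
\end{equation}
For large $n$ this quantity lies between two positive constants, and
$$\frac{N_n(I)-\E N_n(I)}{\sqrt{\Var N_n(I)}}\xrightarrow{d}\BN(0,1).$$
\end{theorem}

The intervals in Theorem \ref{thm:old} are admissible, so the bound on $p_n$ assumed there is unnecessary. For $I=\R$ we have $\Lambda_n(I)\to\frac1{12}\int_0^1(3s^2-1)^2ds=\frac1{15}$, and regularity is automatic by Widom's criterion (see \cite[Theorem 1.9]{Simon}). This gives the following.

\begin{corollary}[The whole real line]\label{cor:line}
Suppose that $\CK$ is a finite union of disjoint nondegenerate intervals, on each of which $\mu$ is doubling and $\mu'>0$ a.e. If $m_4<\infty$, then
$$\frac{\Var N_n(\R)}n\to c_G+\frac{m_4-3}{15}>0,\qquad
\frac{N_n(\R)-\E N_n(\R)}{\sqrt n}\xrightarrow{d}\BN\Big(0,\,c_G+\frac{m_4-3}{15}\Big).$$
\end{corollary}

\begin{remark}
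The corollary covers every Jacobi weight, and more generally every weight $\prod_{i=1}^r|x-x_i|^{s_i}$, with distinct $x_i$ and $s_i>-1$, on finitely many intervals. Rademacher coefficients are allowed. Thus the conjecture in \cite{AN} holds for all these ensembles.
\end{remark}

Our second result concerns the hypotheses. Part (ii) shows in particular that $2+\eps$ moments do not suffice.

\begin{theorem}[Sharpness]\label{thm:sharp}\leavevmode
\begin{enumerate}[(i)]
\item If $I$ is admissible and $\E\xi^4=\infty$, then $\Var N_n(I)/n\to\infty$.
\item There is a symmetric $\xi$, with $\E|\xi|^p<\infty$ for all $p<4$, such that for Chebyshev polynomials the standardization of $N_n(\R)$ does not converge to $\BN(0,1)$.
\item There is a regular measure with support $[-1,1]$ that satisfies the hypotheses of Theorem \ref{thm:old} on every $[a',b']\subset(-1,1)$, and for which Gaussian coefficients give $\Var N_n(\R)\ge n^2/\log^7n$ for infinitely many $n$.
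\end{enumerate}
\end{theorem}

To prove Theorem \ref{thm:CLT}, we write the number of roots as a winding number and smooth it by moving the point that the curve winds around. Closed formulas of this kind for the number of roots were used in \cite{AP1}. The main task is to show that smoothing at a small \emph{fixed} scale costs little variance. We do this using orthogonality and a splitting of the coefficients into three groups, with no Edgeworth expansion and no asymptotic formula for $p_n$. The smoothed statistic is then handled by an invariance principle and Wiener chaos, a combination used in \cite{AP2}.

Rates of convergence, singular measures, and the limit laws for $\E\xi^4=\infty$ are not addressed here.

\subsection{Some preparations}\label{prep}

Fix an admissible $I$ and let $n$ be large. Positive constants $c,C$ may depend on $\mu$, $I$ and the law of $\xi$. The pairing $\ip\cdot\cdot$ and $\Cov$ are bilinear, $|\cdot|$ is the Euclidean norm, and $\Var F=\E|F-\E F|^2$. We write $u\wedge v=u_1v_2-u_2v_1$, $\sinc u=\sin(\pi u)/(\pi u)$, and $D(x,r)$ for a complex disc. A subscript $G$ on $\E$ or $\Var$ refers to Gaussian coefficients. Let $K_n(x,y)=\sum_{j\le n}p_j(x)p_j(y)$ and $\bxi=(\xi_0,\dots,\xi_n)$.

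We call the intervals composing $\CK\cap I'$ \emph{bands}, and their endpoints lying in $I$ \emph{edges}. Each edge borders a gap, that is, a component of $\R\setminus\CK$. Parametrize a band $A$ by $x=x_A+r_A\cos\phi$, $0\le\phi\le\pi$. Near any $\phi$ with $x\in I$, the Green function of $\C\setminus\CK$ is positive and harmonic for $\Im\phi>0$ and vanishes for real $\phi$. By reflection and Hopf's lemma, its normal derivative $\pi r_A\omega(x)\sin\phi$ is analytic and positive. Hence, on $I\cap A$,
$$\theta(x):=1/\omega(x)\asymp\sin\phi,$$
and $\nu((-\infty,x])$ is an analytic function of $\phi$ with nonvanishing derivative.

We use the variable $t=n\nu((-\infty,x])$, so that $x'(t)=\theta(x)/n$. Let $T$ be the set of $t$ for which $x(t)\in I\cap\CK$ is at distance at least $n^{-6/5}$ from all edges. It consists of $O(1)$ intervals of total length $(\nu(I)+o(1))n$. Remove their left endpoints, and divide $T$ into $O(n)$ \emph{cells} $I_k=(t_k^-,t_k^+]$ with lengths in $[1/2,1]$. Set
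$$f_j(t)=\frac{p_j(x(t))}{\sqrt{K_n(x(t),x(t))}},\qquad f=(f_0,\dots,f_n),\qquad X(t)=\ip{f(t)}\bxi,$$
$$u_j=(f_j,f_j'),\qquad U_j=(f_j,f_j',f_j''),\qquad \eta(t)=\max_j|U_j(t)|.$$
Let $N^k(y)\le2n$ be the number of solutions of $X=y$ in $I_k$, with multiplicity and with $N^k(y)=0$ if $X\equiv y$. Put $N=\sum_kN^k(0)$. Finally, let $J_1,J_2,J_3$ be the sets of integers in $[0,n/2)$, $[n/2,3n/4)$ and $[3n/4,n]$.

The estimates that we need from the theory of orthogonal polynomials are proved in Section \ref{sec:bounds}. They are as follows.

\begin{lemma}\label{lemma:bounds}\leavevmode
\begin{enumerate}[(i)]
\item There is $r_1>0$ such that, for each $t\in T$, $f$ extends analytically to $D(t,4r_1)$ with $|f|\le C$. For $0\le m\le3$ and $b\in\C^{n+1}$,
$$\sum_k\sup_{t\in I_k}|\ip b{f^{(m)}(t)}|^2\le C|b|^2.$$
\item For $t\in T$, $\alpha\in\R^2$ and $r=1,2,3$,
$$\sum_{j\in J_r}|\alpha\cdot u_j(t)|\ge c\sqrt n\,|\alpha|.$$
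\item For $0\le l,m\le2$ put $e_{lm}(s,t)=\ip{f^{(l)}(s)}{f^{(m)}(t)}-(-1)^m\sinc^{(l+m)}(s-t)$. The following are all $o(n)$:
$$\int_T\eta\,dt,\quad \int_T\sum_j\Big|f_j''+\frac{\pi^2j^2}{n^2}f_j\Big|^2dt,\quad \int_T|e_{lm}(t,t)|\,dt,\quad \int_{T^2}e_{lm}^2\,ds\,dt.$$
\item Uniformly in $k$ and $y\in\R$, $\P(N^k(y)>C\log^3n)=O(n^{-20})$. Moreover, $\|N_n(I)-N\|_2=O(n^{2/5}\log^3n)$.
\end{enumerate}
\end{lemma}

Part (i) gives $\sum_j|U_j(t)|^2\le C$ and $\int_T|U_j|^2dt\le C$. By duality and Cauchy--Schwarz, it also gives
\begin{equation}\label{eqn:bessel}
\sum_j\Big|\int_TwU_j\,dt\Big|^2+\sum_j\Big(\int_T|w||U_j|^2dt\Big)^2\le C\int_T|w|^2dt,\qquad w\in L^2(T).
\end{equation}
The assumption $m_4<\infty$ is made only in Sections \ref{sec:tail}--\ref{sec:proof}.

\section{Properties of orthogonal polynomials for doubling measures: proof of Lemma \ref{lemma:bounds}}\label{sec:bounds}

For $x$ in a band $A$, put $d(x,y)=n|\phi(x)-\phi(y)|$ if $y\in A$, and $d(x,y)=n$ if $y\in\CK\setminus A$. Let $\fm(x)=\mu\{y:d(x,y)\le1\}$. We use three known results.

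First, the Christoffel function estimate for doubling measures \cite{MT,Varga} gives
\begin{equation}\label{eqn:MT}
|P(y)|^2\le\frac C{\fm(y)}\int_A|P|^2d\mu,\qquad y\in A,\quad\deg P\le2n.
\end{equation}
Second, since $\mu$ is regular and $\mu'>0$ a.e.\ on the bands, \cite[Theorems 1.5, 1.8 and 6.1]{Simon} give
\begin{equation}\label{eqn:Simon}
\tfrac1nK_n(x,x)\,d\mu(x)\to d\nu(x)\quad\text{in total variation on }I.
\end{equation}
Third, by \cite{ELS}, for a.e.\ $x$ with $\mu'(x)>0$ and with $L_n=\mu'(x)K_n(x,x)$,
\begin{equation}\label{eqn:ELS}
\frac{K_n(x+u/L_n,\,x+v/L_n)}{K_n(x,x)}\to\sinc(u-v)\quad\text{locally uniformly in }u,v\in\C.
\end{equation}
Let $\sJ$ be the bounded Jacobi matrix of multiplication by $x$ in the basis $(p_j)$, and write $\sa_j=\sJ_{j-1,j}>0$.

\begin{lemma}\label{lemma:local}
There is $r_0>0$ such that the following hold for $x\in I\cap\CK$, with $\Delta(x)=\theta(x)/n+n^{-2}$ and $D_x=D(x,r_0\Delta(x))$. For $\deg P\le n$,
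\begin{equation}\label{eqn:local}
\sup_{D_x}|P|^2\le CK_n(x,x)\int\frac{|P(y)|^2\,d\mu(y)}{(1+d(x,y))^2}.
\end{equation}
Also $K_n(x,x)\le CK_{\lfloor n/4\rfloor}(x,x)$, and $p_{n+1}$ has $O(1)$ zeros in $D_x$.
\end{lemma}

\begin{proof}
Normalize the band $A$ containing $x$ to be $[-1,1]$, and write $x=\cos\phi_0$. By doubling, there is an integer $s\ge1$ such that $\mu\{d(y,\cdot)\le R\}\le CR^s\fm(y)$ for $y\in A$ and $R\ge1$. In particular $\fm(x)\le C(1+d(x,y))^s\fm(y)$.

We use a standard fast decreasing polynomial. With $m=\lfloor\eps n\rfloor$ and a fixed $L>\operatorname{diam}\CK$, let
$$F(\phi)=\Big(\frac{\sin(m\phi/2)}{m\sin(\phi/2)}\Big)^{2s},\qquad q(\cos\phi)=F(\phi-\phi_0)+F(\phi+\phi_0),$$
$$Q(y)=\frac{q(y)}{q(x)}\Big(1-\frac{(y-x)^2}{L^2}\Big)^{\lfloor n/20\rfloor}.$$
We have $q(x)\ge1$, $|q|\le2e^{C\eps n}$ on $\CK$, and $\dist(I\cap A,\CK\setminus A)>0$. So for a small fixed $\eps$,
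$$\deg Q\le n/4,\qquad Q(x)=1,\qquad |Q(y)|\le C(1+d(x,y))^{-s}\quad\text{on }\CK.$$
It follows that $\int Q^2d\mu\le C\fm(x)$, and so $K_{\lfloor n/4\rfloor}(x,x)\ge c/\fm(x)$.

Applying \eqref{eqn:MT} to $PQ$ gives $|PQ^2|^2\le C\fm(x)^{-1}\int|PQ|^2d\mu$ on $A$. By the Bernstein--Walsh inequality, this bound and the bound $|Q|\le C$ extend to $D(x,\Delta(x))$ with larger constants. Hence $|Q|\ge1/2$ on $D_x$ if $r_0$ is small. This proves \eqref{eqn:local}, and also $K_n(z,\bar z)\le C/\fm(x)$ on $D_x$, which gives the second assertion.

Finally, Gauss quadrature at the zeros $x_i$ of $p_{n+1}$ gives $\sum_iQ(x_i)^2/K_n(x_i,x_i)=\int Q^2d\mu\le C\fm(x)$. Each $x_i\in D_x$ contributes at least $c\,\fm(x)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:bounds}(i)]
On $D_x$ we have $|K_n(z,z)|\le K_n(z,\bar z)\le CK_n(x,x)$. Thus $|K_n(z,z)/K_n(x,x)-1|\le1/2$ on a concentric disc of comparable radius. This gives the bounded analytic extension of $f$. For $P_b=\sum b_jp_j$, \eqref{eqn:local} and Cauchy's estimates give
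\begin{equation}\label{eqn:localf}
\sup_{D(t,r_1)}|\ip b{f^{(m)}}|^2\le C\int\frac{|P_b(y)|^2\,d\mu(y)}{(1+d(x(t),y))^2}.
\end{equation}
Sum this over a maximal $r_1$-separated subset of $T$, and use $\int|P_b|^2d\mu=|b|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:bounds}(ii)]
Let $|\alpha|=1$, $x=x(t)$ and $\theta=\theta(x)$, so $n\theta\ge cn^{2/5}$. By the Christoffel--Darboux formula and Lemma \ref{lemma:local},
\begin{equation}\label{eqn:CD}
w_j:=\sa_{j+1}\,u_j\wedge u_{j+1}=\frac\theta n\,\frac{K_j(x,x)}{K_n(x,x)}\asymp\frac\theta n,\qquad n/4\le j<n.
\end{equation}
Suppose that fewer than $n/100$ indices $j\in J_r$ satisfy $|\alpha\cdot u_j|\ge\eps/\sqrt n$. It suffices to reach a contradiction for a small fixed $\eps$. The constants below do not depend on $\eps$.

Put $\psi_j=\alpha\cdot u_j+i\eps\,\alpha\wedge u_j$. Since $\sum|u_j|^2\le C$, there is a set $J\subset J_r\cap[n/4,n-2]$ with $|J|\ge n/8$ such that
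\begin{equation}\label{eqn:psi}
|\psi_j|^2+|\psi_{j+1}|^2\le C\eps^2/n,\qquad j\in J.
\end{equation}
As $\sa_{j+1}\Im(\bar\psi_j\psi_{j+1})=\eps w_j$, this forces $\theta\le C\eps$. So $x$ is close to an edge. Let $x_*$ be a fixed point of the gap next to that edge, and consider the Hermitian form
$$\CQ(b)=\int(y-x)(y-x_*)|P_b(y)|^2d\mu(y),\qquad \deg P_b\le n-2.$$
By Gauss quadrature, its negative index is at most the number of zeros of $p_{n+1}$ between $x$ and $x_*$. A gap contains at most one zero, so by Lemma \ref{lemma:local} the index is at most $Cn\theta$. We will construct more negative directions than this.

Take $b_j=\chi_j\psi_j$, where $|\chi_j|\le2$ and $\chi$ is supported in $(n/4,n-2]$, and let $\delta_j=\chi_{j+1}-\chi_j$. The three-term recurrence and its derivative show that $\zeta_j=((\sJ-x)\psi)_j$ satisfies $|\zeta_j|\le2\theta|u_j|/n$ for $j<n$. The vector $v=(\sJ-x)b$ has entries
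$$v_j=\sa_{j+1}\delta_j\psi_{j+1}-\sa_j\delta_{j-1}\psi_{j-1}+\chi_j\zeta_j.$$
Consequently
$$\ip v{\bar b}=\sum_j\Big(2i\eps w_j\delta_j\bar\chi_j-\sa_{j+1}|\delta_j|^2\psi_j\bar\psi_{j+1}+|\chi_j|^2\zeta_j\bar\psi_j\Big).$$
This number is real, and $\CQ(b)=|v|^2+(x-x_*)\ip v{\bar b}$. Hence
\begin{equation}\label{eqn:Q}
\begin{split}
\CQ(b)\le{}&-2\eps(x-x_*)\sum_jw_j\Im(\bar\chi_j\chi_{j+1})\\
&+C\sum_j|\delta_j|^2(|\psi_j|^2+|\psi_{j+1}|^2)+\frac{C\theta}n\sum_{\chi_j\ne0}|u_j|^2.
\end{split}
\end{equation}

Let $m=\lceil C_1\eps/\theta\rceil\ge3$, with $C_1$ a large constant. Divide $J$ into runs of $m+2$ successive elements, discarding a remainder. There are at least $cn\theta/\eps$ runs. For each run, let $\chi$ start at $0$ and go once around the polygon with vertices $1-e^{\pm2\pi il/m}$, $0\le l\le m$, with $\delta_j\ne0$ exactly at the first $m$ elements of the run.

The nonzero numbers $\Im(\bar\chi_j\chi_{j+1})$ have a common sign, and their sum is twice the signed area of the polygon. Choose the orientation so that this is the sign of $x-x_*$. By \eqref{eqn:CD}--\eqref{eqn:Q},
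$$\CQ(b)\le-\frac{c\eps\theta}n+\frac{C\eps^2}{mn}+\frac{C\theta}n\sum_{\chi_j\ne0}|u_j|^2.$$
For large $C_1$ this is negative for all but $O(1/\eps)$ runs. Vectors from different runs have supports more than $2$ apart, so they are orthogonal for $\CQ$, whose matrix is pentadiagonal. Thus the negative index is at least $(cn\theta-C)/\eps$. For small $\eps$ and large $n$ this exceeds $Cn\theta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:bounds}(iii)]
By \eqref{eqn:Simon}, every subsequence has a further subsequence along which $\mu'(x)K_{\lfloor\tau n\rfloor}(x,x)/n\to\tau\omega(x)$ for a.e.\ $x\in I\cap\CK$ and all rational $\tau\in(0,1]$. Fix such an interior point $x$ at which \eqref{eqn:ELS} holds and $\mu$ is differentiable, and let $t$ correspond to $x$. Then
$$\sum_{j\le\tau n}f_j(t+u)f_j(t+v)\to\int_0^\tau\cos(\pi s(u-v))\,ds$$
locally uniformly, with all derivatives. Thus $e_{lm}(t+u,t)\to0$ locally uniformly in $u$.

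The limit of $\sum_{j\le\tau n}|U_j(t)|^2$ is continuous in $\tau$ and vanishes at $0$, so $\eta(t)\to0$. The three measures placing the masses $f_j^2$, $f_jf_j''$ and $(f_j'')^2$ at the points $j/n$ converge weakly to $ds$, $-\pi^2s^2ds$ and $\pi^4s^4ds$ on $[0,1]$. Hence $\sum_j|f_j''+(\pi j/n)^2f_j|^2\to0$.

Next let $P=\sum_jf_j^{(m)}(t)p_j$. Its total mass is
$$\int P^2d\mu=|f^{(m)}(t)|^2\to\frac{\pi^{2m}}{2m+1}=\int_\R|\sinc^{(m)}|^2.$$
By the local limit and the differentiability of $\mu$ at $x$, its mass on $x([t-L,t+L])$ tends to $\int_{-L}^L|\sinc^{(m)}|^2$. Therefore \eqref{eqn:localf} gives
$$\limsup_n\int_{s\in T,\ |s-t|>2L}\ip{f^{(l)}(s)}{f^{(m)}(t)}^2ds\le C\int_{|u|>L}|\sinc^{(m)}|^2+\frac CL.$$
Letting $L\to\infty$, we get $\int_Te_{lm}(s,t)^2ds\to0$. All these quantities are uniformly bounded by (i), and $dt=n\,d\nu(x)$. Bounded convergence finishes the proof.
\end{proof}

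For part (iv) we use a rough count which also works outside the support.

\begin{lemma}\label{lemma:rough}
Let $x\in\R$, $|x|\le C$ and $n^{-3}\le r\le C$, and suppose that $p_{n+1}$ has $O(1)$ zeros in $D(x,3r)$. Let $\Phi$ be deterministic and analytic on $D(x,2r)$, with $|\Phi(z)|\le n^{20}K_n(z,\bar z)^{1/2}$. With probability $1-O(n^{-20})$, $H_n-\Phi$ has $O(\log^3n)$ zeros in $D(x,r)$. The same holds for the zeros of $H_n$ in $|z|>4L$, where $\CK\subset[-L,L]$.
\end{lemma}

\begin{proof}
Let $\sJ_n$ be the restriction of $\sJ$ to the coordinates $0,\dots,n$, and let $\mathbf e_n$ be the last coordinate vector. The eigenvalues of $\sJ_n$ are the zeros $x_i$ of $p_{n+1}$, and
$$G(z):=(z-\sJ_n)^{-1}\mathbf e_n=\frac{(p_0(z),\dots,p_n(z))}{\sa_{n+1}p_{n+1}(z)}.$$
The function
$$F(z)=\frac{H_n(z)-\Phi(z)}{\sa_{n+1}p_{n+1}(z)}\prod_{x_i\in D(x,3r)}(z-x_i)$$
is analytic on $D(x,2r)$. It is bounded there by $n^C$ when $|\bxi|\le n^{20}$, which has probability $1-O(n^{-39})$.

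Let $m=2\lceil\log^2n\rceil$. Choose $z_1,\dots,z_m\in D(x,r)$ in conjugate pairs, with $|\Im z_i|\ge r/2$ and mutual distances at least $cr/m$. Put $W(y)=\prod(y-z_i)$, which is positive on $\R$.

Applying \eqref{eqn:CD} away from the edges shows that $\sa_j\ge c/n$ for $n/2\le j\le n$. By the recurrence, a real vector $v$ supported on the last $m$ coordinates can therefore be written as $v=R(\sJ_n)\mathbf e_n$, with $\deg R<m$ and $|R(z_i)|\le(Cn)^m|v|$. Partial fractions give
$$C^{-m}|v|^2\le\ip v{W(\sJ_n)^{-1}v}=-\sum_i\frac{R(z_i)}{W'(z_i)}\ip v{G(z_i)}.$$
Hence $\max_i|\ip v{G(z_i)}|\ge n^{-Cm}|v|$.

Condition on all but the last $m$ coefficients. For $C'$ large, the values of the last $m$ coefficients for which $\max_i|F(z_i)|\le n^{-C'm}$ form a set of diameter at most $1/n$. As $\xi$ is not constant, this set has probability at most $(1-c)^m$. Outside these events, Jensen's inequality bounds the number of zeros in $D(x,r)$ by
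$$C\log\frac{\sup_{D(x,2r)}|F|}{\sup_{D(x,r)}|F|}=O(m\log n).$$
For the last assertion, apply the same argument to $\zeta\mapsto\ip\bxi{G(1/\zeta)}$ on $D(0,1/(2L))$, taking $5L\le|z_i|\le6L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:bounds}(iv)]
For $|y|\le n^{20}$, cover $x(I_k)$ by $O(1)$ small discs and apply Lemma \ref{lemma:rough} with $\Phi(z)=y\sqrt{K_n(z,z)}$. For larger $|y|$, use $|X|\le|\bxi|$.

The set $(I\cap\CK)\setminus x(T)$, together with a $cn^{-2}$-neighborhood of the edges, is covered by $O(n^{2/5})$ discs $D(x,r_0\Delta(x)/3)$. The rest of $(I\setminus\CK)\cap[-4L,4L]$ is covered by $O(\log n)$ discs $D(x,\dist(x,\CK)/3)$. Lemma \ref{lemma:rough} applies to all of these and to $|z|>4L$. On the exceptional event we use $N_n(I)\le n$.
\end{proof}

\section{Winding number decomposition}\label{sec:winding}

This section sets up the smoothing and lists the statements from which Theorem \ref{thm:CLT} will follow.

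{\bf Winding numbers.} Let $Z=(X,X')$. For $y\in\R^2$ outside the null set $Z(\overline{I_k})$, define
$$\Omega_k(y)=\frac1\pi\int_{I_k}\frac{Z'\wedge(Z-y)}{|Z-y|^2}\,dt.$$
Thus $\pi\Omega_k(y)$ is the clockwise angle swept out by $Z-y$, and $|\Omega_k(y)|\le1+N^k(y_1)$. Define $\vartheta\in[0,\pi)$ by $\cot\vartheta=X'/X$, with $\vartheta=0$ when $X=0$, and put
$$\Omega_k^0=N^k(0)+\frac{\vartheta(t_k^+)-\vartheta(t_k^-)}\pi.$$
At a simple root of $X$, the curve $Z$ crosses the vertical axis clockwise. So $\Omega_k^0=\Omega_k(0)$ if $Z\ne0$ on $\overline{I_k}$. More generally, if $Z(\overline{I_k})$ misses the segment $[0,y]$, then
\begin{equation}\label{eqn:boundary}
\Omega_k(y)-\Omega_k^0=\chi(Z(t_k^+),y)-\chi(Z(t_k^-),y).
\end{equation}
Here $\pi\chi(z,y)\in(-\pi,\pi]$ is the clockwise angle from $z$ to $z-y$, taken to be $0$ when undefined.

{\bf Smoothing.} For $\sigma=(\sigma_1,\sigma_2)$, let $\Gamma_\sigma$ be the centered Gaussian measure on $\R^2$ with characteristic function $\widehat\Gamma_\sigma(\alpha)=e^{-(\sigma_1^2\alpha_1^2+\sigma_2^2\alpha_2^2)/2}$. Set
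$$S_k(\sigma)=\int\Omega_k(y)\,\Gamma_\sigma(dy),\qquad S(\sigma)=\sum_kS_k(\sigma).$$
The convolution of $z/|z|^2$ with $\Gamma_\sigma$ is $\frac1{2\pi i}\int\alpha|\alpha|^{-2}e^{i\alpha\cdot z}\widehat\Gamma_\sigma(\alpha)\,d\alpha$. Hence
\begin{equation}\label{eqn:fourier}
S_k(\sigma)=\frac1{2\pi^2i}\int_{\R^2}\frac{\widehat\Gamma_\sigma(\alpha)}{|\alpha|}\int_{I_k}W(t,\alpha)\,dt\,d\alpha,\qquad W=\ip b\bxi e^{i\ip a\bxi},
\end{equation}
where
$$a=a(t,\alpha)=(\alpha\cdot u_j(t))_j,\qquad b=b(t,\alpha)=(u_j'(t)\wedge\alpha/|\alpha|)_j.$$
Note that $|a|\le C|\alpha|$ and $|b|\le C$. Fix
$$\kappa=\tfrac1{200},\qquad\sigma'=(n^{-1/2+\kappa},n^{-1/3}),\qquad\sigma''=(n^{-1/2-\kappa},n^{-1/3}).$$
The following result needs only two moments. Its proof is postponed to Section \ref{sec:decomp}.

\begin{theorem}\label{thm:decomp}
We have $\|N_n(I)-S(\sigma')\|_2=o(\sqrt n)$.
\end{theorem}

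{\bf Conditions to be verified.} When $m_4<\infty$, we will pass to a fixed scale by showing that
\begin{equation}\label{eqn:tail}
\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\Var\big(S(\sigma')-S(\eps,\eps)\big)=0.
\end{equation}
For $g:\R^3\to\R$ write $S[g]=\int_Tg(X,X',X'')\,dt$. Then $S(\eps,\eps)=S[g_\eps]$, where
\begin{equation}\label{eqn:geps}
g_\eps(z)=\frac1\pi\,\frac{z_2^2-z_1z_3}{z_1^2+z_2^2}\Big(1-e^{-(z_1^2+z_2^2)/(2\eps^2)}\Big).
\end{equation}
For a function $F$ of the coefficients, put $\lambda_j(F)=\frac12\E_G[F\cdot(\xi_j^2-1)]$. Bessel's inequality gives
\begin{equation}\label{eqn:lambda}
\sum_j\lambda_j(F)^2\le\tfrac12\Var_GF.
\end{equation}
Call $g$ a \emph{cosine sum} if it is a finite real linear combination of functions $\cos(v\cdot z)$, $v\in\R^3$. For such $g$ and $F=S[g]$, we will show that
\begin{equation}\label{eqn:normal}
\E e^{iu(F-\E F)/\sqrt n}-e^{-u^2\Var F/(2n)}\to0\qquad(u\in\R),
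\end{equation}
and that, for a constant $v_g\ge0$ depending only on $g$,
\begin{equation}\label{eqn:single}
\Var F=v_g\,\nu(I)\,n+(m_4-3)\sum_j\lambda_j(F)^2+o(n).
\end{equation}

\section{Characteristic functions and small ball estimates}\label{sec:char}

Let $\varphi$ be the characteristic function of $\xi$. For $a\in\R^{n+1}$, put
$$\Theta(a)=\sum_j(1-|\varphi(a_j)|^2)=\frac12\sum_j\E|e^{ia_j(\xi-\xi')}-1|^2,$$
where $\xi'$ is an independent copy of $\xi$. This is a variant of the $\xi$-norm of Tao and Vu \cite{TV}. The function $\sqrt\Theta$ is even, subadditive and at most $|a|$.

We have $|\varphi'(u)|^2=|\Cov(\xi,e^{iu\xi})|^2\le1-|\varphi(u)|^2$ and $|\varphi''|\le1$. Also, the product of all but at most two of the $|\varphi(a_j)|$ is at most $e^{1-\Theta(a)/2}$. Expanding the linear forms and using Cauchy--Schwarz, we obtain
\begin{equation}\label{eqn:char}
\big|\E\,\ip b\bxi^l\ip{b'}\bxi^me^{i\ip a\bxi}\big|\le C|b|^l|b'|^me^{-\Theta(a)/4},\qquad l,m\in\{0,1\}.
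\end{equation}
We write $a^r$ for the vector obtained from $a$ by setting the coordinates outside $J_r$ to zero.

\begin{lemma}\label{lemma:good}
There are $c_1\in(0,1)$ and a symmetric set of $O(n)$ \emph{bad} pairs of cells with the following property. If $(I_k,I_{k'})$ is \emph{good}, that is, not bad, then for $s\in I_k$, $t\in I_{k'}$, $|\alpha|+|\beta|\le c_1\sqrt n$ and $r=1,2,3$,
\begin{equation}\label{eqn:good}
\Theta\big(a^r(s,\alpha)+a^r(t,\beta)\big)\ge c(|\alpha|^2+|\beta|^2).
\end{equation}
For $\beta=0$ this holds for all $s\in T$.
\end{lemma}

\begin{proof}
Let $|\alpha|=1$. By Lemma \ref{lemma:bounds}(ii), the vector $v=n^{-1/2}\operatorname{sgn}a^r(s,\alpha)$ satisfies $\ip v{a(s,\alpha)}\ge3c_2$ for a constant $c_2>0$. The map $(s,\alpha)\mapsto a(s,\alpha)$ is uniformly Lipschitz on $I_k\times S^1$. So we can attach $O(1)$ such test vectors to each cell $I_k$ and each $r$, in such a way that for all $s\in I_k$ and $\alpha\in\R^2$ one of them satisfies $\ip v{a(s,\alpha)}\ge2c_2|\alpha|$.

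Declare $(I_k,I_{k'})$ and $(I_{k'},I_k)$ bad if $|\ip v{a(t,\beta)}|>c_2|\beta|$ for some test vector $v$ of $I_k$, some $t\in I_{k'}$ and some $\beta$. By Lemma \ref{lemma:bounds}(i), each test vector creates $O(1)$ bad pairs.

Take a good pair, and assume $|\alpha|\ge|\beta|$. The vector $a=a^r(s,\alpha)+a^r(t,\beta)$ satisfies
$$\sum|a_j|\ge c_2\sqrt n\,|\alpha|,\qquad\sum a_j^2\le C|\alpha|^2.$$
The same is true for any $s$ if $\beta=0$. Choose $c_0$ so that $1-|\varphi(u)|^2\ge u^2/2$ for $|u|\le c_0$. The entries with $|a_j|>c_0$ contribute at most $C|\alpha|^2/c_0\le c_2\sqrt n|\alpha|/2$ to the first sum, if $c_1$ is small. By Cauchy--Schwarz, the squares of the other entries sum to at least $c|\alpha|^2$.
\end{proof}

For discrete $\xi$, the function $\Theta$ can be small again at frequencies of order $\sqrt n$. We next show that this happens rarely within every good pair. Let
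$$\CR=\{\alpha:\ |\alpha_1|\le n^{1/2+2\kappa},\ |\alpha_2|\le n^{1/3+\kappa}\}.$$

\begin{lemma}\label{lemma:resonance}
For every good pair,
$$\int_{I_k\times I_{k'}}\int_{\substack{\alpha,\beta\in\CR\\|\alpha|+|\beta|>c_1\sqrt n}}e^{-\Theta(a(s,\alpha)+a(t,\beta))/4}\,d\alpha\,d\beta\,ds\,dt=O(n^{-1/10}).$$
\end{lemma}

\begin{proof}
By symmetry we may assume $|\alpha_1|\ge c_1\sqrt n/3$. Fix $t$, and call $(s,\alpha,\beta)$ resonant if $\Theta(a(s,\alpha)+a(t,\beta))\le n^\kappa$. The other triples make a negligible contribution, so it is enough to bound the volume of the resonant ones.

Divide the range of $(s,\alpha_1,\beta_1)$ into $O(n^{9\kappa})$ boxes with sides $n^{-3\kappa}$, $n^{1/2-\kappa}$, $n^{1/2-\kappa}$. Let $(s,\alpha,\beta)$ and $(s+h,\alpha^*,\beta^*)$ be resonant triples in one box. Put
$$\tilde\alpha=\alpha^*-\alpha+(0,h\alpha_1^*),\qquad\tilde\beta=\beta^*-\beta.$$
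Both vectors are $o(\sqrt n)$. By Taylor's formula,
$$|a(s+h,\alpha^*)-a(s,\alpha)-a(s,\tilde\alpha)|\le C(h^2|\alpha_1^*|+|h\alpha_2^*|).$$
Subadditivity of $\sqrt\Theta$ and \eqref{eqn:good} now give
\begin{equation}\label{eqn:res}
|\tilde\alpha|+|\tilde\beta|\le C(n^{\kappa/2}+h^2|\alpha_1^*|+|h\alpha_2^*|).
\end{equation}
Since $h=o(1)$, the second coordinate of $\tilde\alpha$ shows that $|h\alpha_1^*|\le Cn^{1/3+\kappa}$. Thus $|h|\le Cn^{-1/6+\kappa}$.

For each fixed $s$, \eqref{eqn:res} with $h=0$ shows that the resonant $(\alpha,\beta)$ in the box form a set of diameter $O(n^{\kappa/2})$, hence of volume $O(n^{2\kappa})$. The total volume is $O(n^{-1/6+12\kappa})=O(n^{-1/10})$.
\end{proof}

For $\delta\in(0,1]^2$ with $\delta_2^2\le\delta_1$, let $B_k(\delta)$ be the event that $Z(\overline{I_k})$ meets the rectangle $R_\delta=[-\delta_1,\delta_1]\times[-\delta_2,\delta_2]$.

\begin{lemma}\label{lemma:smallball}\leavevmode
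\begin{enumerate}[(i)]
\item If $\delta_1,\delta_2\ge n^{-1/2}$, then $\P(B_k(\delta))\le C\delta_1$, and $\P(|X(t)-y|\le\delta_1)\le C\delta_1$ for all $t\in T$, $y\in\R$.
\item If $\delta_1\ge n^{-1/2-\kappa}$ and $\delta_2\ge n^{-1/3}$, then $\P(B_k(\delta)\cap B_{k'}(\delta))\le C\delta_1^2$ for good pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_k^2=C\int_{I_k}(1+|X''|^2+|X'''|^2)\,dt$, with $C$ so large that $M_k\ge1+\sup_{I_k}|X''|$. If $Z(t_0)\in R_\delta$ with $t_0\in\overline{I_k}$, then $Z(t)\in3R_\delta$ for all $t\in I_k$ with $|t-t_0|\le\delta_2/M_k$.

We use Esseen's smoothing argument. Fix an integrable $\psi\ge\mathbf 1_{[-3,3]}$ with Fourier transform supported in $[-c_1/2,c_1/2]$, and put $\Psi(z)=\psi(z_1/\delta_1)\psi(z_2/\delta_2)$. Then
$$\mathbf 1_{B_k(\delta)}\le\frac{4M_k}{\delta_2}\int_{I_k}\Psi(Z(t))\,dt,\qquad|\widehat\Psi|\le C\delta_1\delta_2.$$
In case (ii), $\widehat\Psi$ is supported in $\CR$. Use $M_kM_{k'}\le M_k^2+M_{k'}^2$, Fourier inversion and \eqref{eqn:char} to get
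$$\P(B_k\cap B_{k'})\le C\delta_1^2\int_{I_k\times I_{k'}}\int_{\CR^2}e^{-\Theta(a(s,\alpha)+a(t,\beta))/4}\,d\alpha\,d\beta\,ds\,dt.$$
The integral is $O(1)$ by Lemmas \ref{lemma:good} and \ref{lemma:resonance}.

In case (i), all frequencies satisfy $|\alpha|\le c_1\sqrt n$. The same argument, with $M_k\le M_k^2$ and \eqref{eqn:good} for $\beta=0$, gives the first bound. For the second, use $\psi((X(t)-y)/\delta_1)$.
\end{proof}

\begin{lemma}\label{lemma:cell}
If $n^{-1}\le|\sigma|\le1$, then $\|S_k(\sigma)-\Omega_k^0\|_2\le C|\sigma|^{1/8}$ for all $k$.
\end{lemma}

\begin{proof}
Let $t\in I_k$ and $M=\sup_{D(t,2r_1)}|X|$. Lemma \ref{lemma:bounds}(i) and subharmonicity give $\E M^2\le C$. By Jensen's inequality, $X-y$ has at most $C\log(1+2M/|X(t)-y|)$ zeros in $D(t,r_1)$. So Lemma \ref{lemma:smallball}(i) gives $\P(N^k(y)\ge m)\le Ce^{-cm}+Cn^{-1/2}$. Together with Lemma \ref{lemma:bounds}(iv), this yields $\E N^k(y)^4\le C$, uniformly in $k$ and $y\in\R$.

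Take $\delta_1=\delta_2=|\sigma|^{1/2}$. Outside $B_k(\delta)$, and for $y\in\R^2$ with $|y|\le\delta_1/2$, the right side of \eqref{eqn:boundary} is $O(|y|/\delta_1)$. Hence in all cases
$$|\Omega_k(y)-\Omega_k^0|\le C\big(1+N^k(0)+N^k(y_1)\big)\big(\mathbf 1_{B_k(\delta)}+|y|/\delta_1\big).$$
The $L^2$ norm of the right side is $O(\delta_1^{1/4}+|y|/\delta_1)$. Integrate against $\Gamma_\sigma$.
\end{proof}

\section{Smoothing at a fixed scale: Verification of Condition \eqref{eqn:tail}}\label{sec:tail}

Assume now that $m_4<\infty$. For $g\in C^2(\R^3;\C)$, let
$$\|g\|_*=\sup_z\frac{|g(z)|+|\nabla g(z)|+|\nabla^2g(z)|}{(1+|z|)^2}.$$

\begin{lemma}\label{lemma:ES}
Let $J\subset\{0,\dots,n\}$ and $Y(t)=\sum_{j\in J}\xi_jU_j(t)$. For $w\in L^2(T)$ and any square integrable random variable $V$,
$$\Var\int_Tw\,g(Y)\,dt\le C\|g\|_*^2\int_T|w|^2dt,\qquad\int_T|\Cov(V,g(Y(t)))|^2dt\le C\|g\|_*^2\|V\|_2^2.$$
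\end{lemma}

\begin{proof}
The second inequality follows from the first by duality. For the first, let $\|g\|_*=1$. Treating $|h|\le1$ and $|h|>1$ separately, we have
\begin{align*}
|g(z+h)-g(z)-\nabla g(z)\cdot h|&\le C(1+|z|)^2|h|^2,\\
|\nabla g(z+h)-\nabla g(z)|&\le C(1+|z|)^2(|h|+|h|^2).
\end{align*}
Let $F=\int_Twg(Y)\,dt$. For $j\in J$, let $F_j$ and $Y_j$ be obtained from $F$ and $Y$ by setting $\xi_j=0$. Then $Y_j$ is independent of $\xi_j$, and $\|Y_j(t)\|_4\le C$. The two inequalities, applied in turn with $z=Y_j$ and $h=\xi_jU_j$, give
\begin{align*}
\|F-F_j\|_2&\le\Big\|\int_Tw\,\nabla g(Y_j)\cdot U_j\,dt\Big\|_2+C\int_T|w||U_j|^2dt\\
&\le\Big\|\int_Tw\,\nabla g(Y)\cdot U_j\,dt\Big\|_2+C\int_T|w||U_j|^2dt.
\end{align*}
Now use the Efron--Stein inequality $\Var F\le\sum_j\|F-F_j\|_2^2$, together with \eqref{eqn:bessel} and $\E|\nabla g(Y(t))|^2\le C$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:tail}]
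Fix $\eps<1/2$. Put $R_k=S_k(\sigma')-S_k(\eps,\eps)$ and $R=\sum_kR_k$. For large $n$, the multiplier of $R_k$ in \eqref{eqn:fourier} satisfies
$$\frac{|\widehat\Gamma_{\sigma'}(\alpha)-\widehat\Gamma_{(\eps,\eps)}(\alpha)|}{|\alpha|}\le\eps^2|\alpha|.$$
Its integral over $|\alpha|>c_1\sqrt n/2$ is $O(e^{-n^\kappa})$, and $\|W\|_2\le C$. We may therefore omit these frequencies.

Let $\sE_r$ denote integration over $(\xi_j)_{j\in J_r}$, and let $\Pi=(1-\sE_1)(1-\sE_2)(1-\sE_3)$. These are commuting orthogonal projections, and
$$1=\Pi+\sE_1+(1-\sE_1)\sE_2+(1-\sE_1)(1-\sE_2)\sE_3.$$
Hence
\begin{equation}\label{eqn:three}
\Var R\le\|\Pi R\|_2^2+\sum_{r=1}^3\Var\sE_rR.
\end{equation}

By independence,
$$\sE_rW(t,\alpha)=\big(w_0(t)\ip{b-b^r}\bxi+w_1(t)\big)e^{i\ip{a-a^r}\bxi}.$$
Here $w_0,w_1$ are deterministic, and they are $O(e^{-c|\alpha|^2})$ by \eqref{eqn:char} and \eqref{eqn:good}. Lemma \ref{lemma:ES} applies to both terms, with $J$ the complement of $J_r$ and $\|g\|_*\le C(1+|\alpha|)^2$. By Minkowski's inequality,
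$$(\Var\sE_rR)^{1/2}\le C\sqrt n\int\eps^2|\alpha|(1+|\alpha|)^2e^{-c|\alpha|^2}d\alpha\le C\eps^2\sqrt n.$$

Next write $\|\Pi R\|_2^2=\sum_{k,k'}\E[\Pi R_k\,\Pi R_{k'}]$. By Lemma \ref{lemma:cell}, the bad pairs contribute $O(\eps^{1/4}n)$.

For the good pairs, splitting $b=b^1+b^2+b^3$ writes $W$ as a sum of three products $V_1V_2V_3$, where each $V_r$ is either $e^{i\ip{a^r}\bxi}$ or $\ip{b^r}\bxi e^{i\ip{a^r}\bxi}$. The projection $\Pi$ centers each factor. Thus $\E[\Pi W(s,\alpha)\,\Pi W(t,\beta)]$ is a sum of nine products $\rho_1\rho_2\rho_3$, where
$$\rho_r=\Cov\big(V_r(s,\alpha),\widetilde V_r(t,\beta)\big)$$
and $\widetilde V_r$ is again of one of the two types. On good pairs, \eqref{eqn:char} and \eqref{eqn:good} give $|\rho_3|\le Ce^{-c(|\alpha|^2+|\beta|^2)}$. For the other two factors, Lemma \ref{lemma:ES} and Cauchy--Schwarz give
$$\int_{T^2}|\rho_1\rho_2|\,ds\,dt\le Cn(1+|\beta|)^4.$$
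Integrating against $\eps^4|\alpha||\beta|\,d\alpha\,d\beta$, we find that the good pairs contribute $O(\eps^4n)$. By \eqref{eqn:three}, $\limsup_n\Var R/n\le C\eps^{1/4}$.
\end{proof}

\section{Verification of Condition \eqref{eqn:normal} and Condition \eqref{eqn:single}}\label{sec:smooth}

Fix $v\in\R^3$. In this section $a_j=v\cdot U_j(t)$, and constants may depend on $v$. We compare the exponential of $i\ip a\bxi$ with a product as in McLeish \cite{McL}:
$$\CE=e^{i\ip a\bxi},\qquad\CM=\rho\prod_j(1+ia_j\xi_j),\qquad\rho=e^{-|a|^2/2}.$$
We write $o_*$ for a quantity dominated, uniformly in $n$ and $j$, by a bounded function of $\eta(t)$ that tends to $0$ with $\eta(t)$. By Lemma \ref{lemma:bounds}(iii), $\int_T|o_*|\,dt=o(n)$.

\begin{lemma}\label{lemma:multilinear}
The variable $R=\int_T\big(\CE-\CM+\frac\rho2\sum_ja_j^2\xi_j^2\big)dt$ has variance $o(n)$.
\end{lemma}

\begin{proof}
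We have $\E[e^{iu\xi}(1-iu\xi)]=1+u^2/2+o(u^2)$ and $\E|1+iu\xi|^2=1+u^2$. Multiplying over $j$ gives $\|\CE-\CM\|_2=o_*$. Likewise $\E\CE=\rho+o_*$.

Let $\CE_j,\CM_j,R_j$ be obtained by setting $\xi_j=0$. Then $\|\CE-\CE_j\|_2+\|\CM-\CM_j\|_2\le2|a_j|$. Moreover,
$$(\CE-\CM)-(\CE_j-\CM_j)=ia_j\xi_j(\CE_j-\CM_j)+O(a_j^2\xi_j^2)$$
has $L^2$ norm $|a_j|\,o_*$. Expanding $e^{ia_j\xi_j}$ to second order gives
$$R-R_j=i\xi_j\int_Ta_j(\CE_j-\CM_j)\,dt-\frac{\xi_j^2}2\int_Ta_j^2(\CE_j-\rho)\,dt+\int_TO\big(a_j^2\xi_j^2\min(1,|a_j\xi_j|)\big)dt.$$
Since $m_4<\infty$, the preceding bounds imply
$$\|R-R_j\|_2\le\Big\|\int_Ta_j(\CE-\CM)\,dt\Big\|_2+C\Big\|\int_Ta_j^2(\CE-\E\CE)\,dt\Big\|_2+\int_Ta_j^2\,o_*\,dt.$$
By \eqref{eqn:bessel}, the squares of the first and third terms sum over $j$ to $o(n)$. By Lemma \ref{lemma:ES}, those of the second sum to at most $C\int_T\sum_ja_j^4\,dt=o(n)$. The Efron--Stein inequality completes the proof.
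\end{proof}

Take real parts and linear combinations. For a cosine sum $g$ and $F=S[g]$, we obtain
\begin{equation}\label{eqn:expansion}
\Big\|F-\E F-\sum_{q\ge2}P_q(\bxi)-\sum_j\ell_j(\xi_j^2-1)\Big\|_2=o(\sqrt n).
\end{equation}
Here $\ell_j=O(1)$, and $P_q$ is a homogeneous multilinear polynomial of degree $q$ which vanishes for odd $q$. Neither depends on the law of $\xi$. Explicitly,
$$P_q=\frac1{q!}\sum_{j_1,\dots,j_q\text{ distinct}}h_q(j_1,\dots,j_q)\,\xi_{j_1}\cdots\xi_{j_q},$$
where $h_q$ is a combination, with bounded coefficients, of $O(1)$ tensors $\int_T\rho\,a^{\otimes q}dt$.

\begin{proof}[Proof of \eqref{eqn:normal}]
Let $\Phi$ be a tensor of order $r\ge1$. Using Lemma \ref{lemma:bounds}(i) in one index and Cauchy--Schwarz in the others, we get $\int_T|\ip\Phi{a^{\otimes r}}|^2dt\le C^r|\Phi|^2$. So for $1\le r<q$, the tensor $h_q$, viewed as a matrix with $r$ row indices and $q-r$ column indices, has operator norm at most $C^q$.

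Taking $r=1$ gives $|h_q(j,\cdot)|\le C^q$ for every $j$, and hence $\|P_q\|_2^2\le nC^q/q!$. It therefore suffices to prove \eqref{eqn:normal} for
$$\sum_{2\le q\le Q}P_q(\bxi)+\sum_j\ell_j(\xi_j^2-1),\qquad Q\text{ fixed}.$$

Following Lindeberg's method as in \cite{MOO}, replace the pairs $(\xi_j,\xi_j^2-1)$, one at a time, by independent centered Gaussian pairs with the same covariance. At step $j$, the part depending on the $j$th pair is $\xi_jV_j+\ell_j(\xi_j^2-1)$. Here $V_j$ is multilinear of degree less than $Q$ in the other variables, and $\|V_j\|_2\le C$.

By hypercontractivity for multilinear polynomials in independent standardized variables with bounded fourth moments \cite{MOO}, we have $\|V_j\|_4\le C_Q$. Thus the squares of these parts are uniformly integrable, before and after the replacement. A second order Taylor expansion shows that each step changes the characteristic function at $u/\sqrt n$ by $o(1/n)$, uniformly in $j$. The variance is unchanged.

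We are left with a finite sum of Wiener chaoses. Deleting the diagonals of $h_q$ multiplies the operator norms above by at most a constant depending on $q$. Indeed $\mathbf 1_{j=j'}=\E\,\epsilon_j\epsilon_{j'}$ for independent signs $\epsilon_j$, and multiplying rows or columns by signs preserves the norm. After division by $\sqrt n$, the kernels therefore have bounded norm, and all their contractions of order $1\le r<q$ have norm $O(n^{-1/2})$.

By the theorems of Nualart--Peccati and Peccati--Tudor \cite{NP,PT}, chaoses of distinct orders with convergent variances and vanishing contractions converge jointly to independent Gaussians. Applying this along subsequences proves \eqref{eqn:normal}.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:single}]
The terms $P_q$ and $\xi_j^2-1$ in \eqref{eqn:expansion} are mutually orthogonal, and $\|P_q\|_2$ does not depend on the law of $\xi$. Therefore
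$$\Var F=\Var_GF+(m_4-3)\sum_j\ell_j^2+o(n).$$
The Gaussian case of \eqref{eqn:expansion} and \eqref{eqn:lambda} give $\sum_j(\ell_j-\lambda_j(F))^2=o(n)$. Finally, for Gaussian coefficients,
$$\Cov(\cos\ip a\bxi,\cos\ip{a'}\bxi)=e^{-(|a|^2+|a'|^2)/2}\big(\cosh\ip a{a'}-1\big).$$
On bounded sets $|\cosh x-\cosh y|\le C|x-y|(|x|+|y|)$, and $\sinc$ and its derivatives lie in $L^2(\R)$. By Lemma \ref{lemma:bounds}(iii), we change $\Var_GF$ by only $o(n)$ if we replace $X$ by the stationary Gaussian process $X_\infty$ with covariance $\sinc$. Hence $\Var_GF=v_g|T|+o(n)$, where $v_g$ is the integral of the covariance function of $g(X_\infty,X_\infty',X_\infty'')$.
\end{proof}

\section{Proof of Theorem \ref{thm:CLT}}\label{sec:proof}

{\bf Approximation.} The function $g_\eps$ in \eqref{eqn:geps} is smooth and even, and it is $O_\eps(1+|z|)$ together with its first two derivatives. Cut it off smoothly at a large radius $L$, and extend the result with period $10L$ in each variable. This changes it by $O_\eps(1/L)$ in $\|\cdot\|_*$. Taking Fej\'er means, we find a cosine sum $\tilde g_\eps$ with $\|g_\eps-\tilde g_\eps\|_*\le\eps$. It does not depend on $\mu$, $I$ or $\xi$.

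By Theorem \ref{thm:decomp}, \eqref{eqn:tail} and Lemma \ref{lemma:ES},
$$\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\Var\big(N_n(I)-S[\tilde g_\eps]\big)=0,$$
both for $\xi$ and for Gaussian coefficients. Hence $\Var N_n(I)=O(n)$, and \eqref{eqn:normal} holds for $F=N_n(I)$.

The Gaussian case of \eqref{eqn:single} shows that $v_{\tilde g_\eps}$ converges to an absolute constant, which is the limit of $\Var_GN_n(I)/(n\nu(I))$. By Theorem \ref{thm:old}, this constant is $c_G$. Using \eqref{eqn:single}, \eqref{eqn:lambda} and Lemma \ref{lemma:bounds}(iv), we conclude that
\begin{equation}\label{eqn:var2}
\Var N_n(I)=c_G\nu(I)n+(m_4-3)\sum_j\lambda_j(N)^2+o(n).
\end{equation}

{\bf The kurtosis term.} The number $\lambda_j(N)$ is the derivative of $\E_GN$ with respect to the variance of $\xi_j$. Since $|f|=1$ and $\ip f{f'}=0$, the Kac--Rice formula gives
$$\lambda_j(N)=\frac1{2\pi}\int_T\Big(\frac{(f_j')^2}{|f'|}-|f'|f_j^2\Big)dt.$$
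Note that $|f'|\ge c$ by Lemma \ref{lemma:bounds}(ii). We make three replacements, each of which changes the vector $(\lambda_j(N))_j$ by $o(\sqrt n)$ in Euclidean norm.

First, replace $|f'|$ by $\pi/\sqrt3$, using Lemma \ref{lemma:bounds}(iii) and \eqref{eqn:bessel}. Second, replace $\int_T(f_j')^2$ by $(\pi j/n)^2\int_Tf_j^2$, using integration by parts and Lemma \ref{lemma:bounds}(iii). The boundary terms have norm $O(1)$. Third, replace $\int_Tf_j^2$ by $\mu_j=\int_Ip_j^2d\mu$. Both are bounded, and by \eqref{eqn:Simon},
$$\sum_j\Big|\int_Tf_j^2\,dt-\mu_j\Big|\le\big\|n\mathbf 1_{x(T)}\nu-\mathbf 1_IK_n(x,x)\mu\big\|_{TV}=o(n).$$
The resulting vector has entries $(3j^2/n^2-1)\mu_j/(2\sqrt3)$. Therefore
\begin{equation}\label{eqn:Lambda}
\sum_j\lambda_j(N)^2=n\Lambda_n(I)+o(n),
\end{equation}
and \eqref{eqn:var2} becomes \eqref{eqn:var}.

{\bf Positivity.} By \eqref{eqn:Simon} and summation by parts, $\frac1{12n}\sum_j(3j^2/n^2-1)^2\mu_j\to\nu(I)/15$. Cauchy--Schwarz and $0\le\mu_j\le1$ then give
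\begin{equation}\label{eqn:range}
\frac{\nu(I)^2}{15}-o(1)\le\Lambda_n(I)\le\frac{\nu(I)}{15}+o(1).
\end{equation}
As $m_4\ge1$, it remains to check that $c_G>2/15$.

By the Chebyshev case \cite{AL,ADL}, $c_G$ is the asymptotic variance per unit length of the number of zeros of $X_\infty$. It is the sum of the contributions of the Wiener chaoses. The second chaos is $\frac1{2\sqrt3}\int(3\pi^{-2}(X_\infty')^2-X_\infty^2)\,dt$. By Plancherel's theorem it contributes $\frac16\int_0^1(3s^2-1)^2ds=\frac2{15}$.

The fourth chaos contributes a positive multiple of the integral of $h^2$ over $\{s\in[-\pi,\pi]^4:\sum s_i=0\}$, where the spectral kernel $h$ is a polynomial. Its value $h(0)$ is the coefficient of the fourth Hermite polynomial of $X_\infty$ in the expansion of $\delta_0(X_\infty)|X_\infty'|$, which is nonzero. So this contribution is positive and $c_G>2/15$. (Numerically, $2c_G\approx0.558$ by \cite{GW}.)

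Thus $\Var N_n(I)\asymp n$, and \eqref{eqn:normal} for $F=N_n(I)$ gives the central limit theorem. \qed

\section{Proof of Theorem \ref{thm:decomp}}\label{sec:decomp}

By Lemma \ref{lemma:bounds}(iv), we may replace $N_n(I)$ by $N$. We compare both $N$ and $S(\sigma')$ with $S(\sigma'')$.

Let $\delta=\sigma''\log n$ and $B_k=B_k(\delta)$. The terms in \eqref{eqn:boundary} and the increments of $\vartheta$ are bounded and telescope. So for a.e.\ $y\in R_\delta$,
$$\Big|\sum_k\Omega_k(y)-N\Big|\le C+C\sum_k\mathbf 1_{B_k}\big(1+N^k(0)+N^k(y_1)\big).$$
For other $y$ the left side is $O(n^2)$, and these $y$ have $\Gamma_{\sigma''}$-measure $O(e^{-(\log n)^2/2})$. Lemma \ref{lemma:bounds}(iv) and Minkowski's inequality give
$$\|S(\sigma'')-N\|_2\le C+C\log^3n\,\Big\|\sum_k\mathbf 1_{B_k}\Big\|_2.$$
For bad pairs use Lemma \ref{lemma:smallball}(i), with $\delta_1$ enlarged to $n^{-1/2}$. For good pairs use part (ii). This gives
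$$\E\Big(\sum_k\mathbf 1_{B_k}\Big)^2\le Cn^{1/2}+Cn^{1-2\kappa}\log^2n.$$
Hence $\|S(\sigma'')-N\|_2=o(\sqrt n)$.

Now put $R_k=S_k(\sigma'')-S_k(\sigma')$. By Lemma \ref{lemma:cell}, the bad pairs contribute $O(n^{11/12})$ to $\sum_{k,k'}\E R_kR_{k'}$. The multiplier of $R_k$ in \eqref{eqn:fourier} has integral $O(e^{-n^\kappa})$ outside $\CR$, and it is bounded by
$$\frac{\min(1,(\sigma_1'\alpha_1)^2)}{|\alpha|}\le\min\big(n^{-1+2\kappa}|\alpha|,\ n^{-1/2+\kappa}\big).$$
For a good pair, apply \eqref{eqn:char} to $\E[W(s,\alpha)W(t,\beta)]$. Where $|\alpha|+|\beta|\le c_1\sqrt n$, use the first bound on the multiplier and Lemma \ref{lemma:good}. On the rest of $\CR^2$, use the second bound and Lemma \ref{lemma:resonance}. We get
$$|\E R_kR_{k'}|\le Cn^{-2+4\kappa}+Cn^{-1+2\kappa-1/10}=o(1/n).$$
Summing over the $O(n^2)$ good pairs shows that $\|S(\sigma'')-S(\sigma')\|_2=o(\sqrt n)$. \qed

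\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{The fourth moment} We bound the variance from below by testing against functions of a single coefficient.

\begin{lemma}\label{lemma:test}
Let $h=h_n(\xi)\in L^2$ satisfy $\E h=\E\xi h=0$, $\E\xi^2h=1$ and $\E\xi^2|h|=O(1)$. Suppose that $\zeta(t)=\E[\xi^2|h|\min(1,\eta(t)|\xi|)]$ satisfies $\int_T\zeta\,dt=o(n)$. Then
$$\E h^2\cdot\Var S(\sigma')\ge\big(\nu(I)^2/15-o(1)\big)n.$$
The same holds along a subsequence.
\end{lemma}

\begin{proof}
Let $a,b,W$ be as in \eqref{eqn:fourier}. Let $\CE_j$ and $W_j$ be $e^{i\ip a\bxi}$ and $W$ with $\xi_j$ set to $0$. Then
$$\E[Wh(\xi_j)]=b_j\,\E[\xi he^{ia_j\xi}]\,\E\CE_j+\E[he^{ia_j\xi}]\,\E W_j.$$
The two expectations involving $h$ equal $ia_j$ and $-a_j^2/2$, with relative errors $O((1+|\alpha|)\zeta(t))$. For fixed $\alpha$, expanding $\varphi$ and $\varphi'$ at $0$ gives
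$$\E\CE_j=e^{-|a|^2/2}+o_*,\qquad\E W_j=i\ip abe^{-|a|^2/2}+o_*.$$
For $|\alpha|\le c_1\sqrt n$, these expectations and their main terms are $O(e^{-c|\alpha|^2})$, by \eqref{eqn:char} and \eqref{eqn:good}. Larger frequencies are negligible in $S(\sigma')$.

Integrate as in \eqref{eqn:fourier}, using dominated convergence in $\alpha$. Up to a superpolynomially small error,
$$\E[S(\sigma')h(\xi_j)]=\tilde\lambda_j+\int_T|U_j|^2\,O(\zeta+o_*)\,dt,$$
where $\tilde\lambda_j$ depends neither on $h$ nor on the law of $\xi$. By \eqref{eqn:bessel}, the squares of the errors sum to $o(n)$.

Apply this first to Gaussian coefficients and $h=(\xi^2-1)/2$. Theorem \ref{thm:decomp}, \eqref{eqn:lambda} and \eqref{eqn:Lambda} give $\sum\tilde\lambda_j^2=n\Lambda_n(I)+o(n)$. The lemma now follows from \eqref{eqn:range} and Bessel's inequality for the orthogonal variables $h(\xi_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
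If $\E\xi^4=\infty$, the functional $h\mapsto\E\xi^2h$ on bounded functions of $\xi$ is unbounded in the $L^2$ norm. It remains unbounded under the two continuous constraints $\E h=\E\xi h=0$. So there are fixed bounded $h$ as in Lemma \ref{lemma:test} with $\E h^2$ arbitrarily small; for a fixed $h$ we have $\zeta=o_*$. Hence $\Var S(\sigma')/n\to\infty$, and Theorem \ref{thm:decomp} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
We will choose $n_k\ge\max(e^k,2n_{k-1})$ inductively. Put $L_k=n_k^{1/4}\log n_k$ and $q_k=1/(kn_k)$. Let $\xi^*$ be symmetric, with $|\xi^*|$ taking the values $1,L_1,L_2,\dots$ with probabilities proportional to $1,q_1,q_2,\dots$. Let $\xi=\xi^*/\|\xi^*\|_2$. All its moments of order less than $4$ are finite.

The law of $\xi^*$ conditioned on $|\xi^*|<L_k$ is bounded and depends only on $n_1,\dots,n_{k-1}$. By Theorem \ref{thm:CLT}, we can take $n_k$ so large that $\Var N_{n_k}(\R)\le n_k\log n_k$ for this conditional law. The condition holds for all $n_k+1$ coefficients with probability $1-O(1/k)$. So, with probability tending to one, $N_{n_k}(\R)$ is within $\sqrt{n_k}\log n_k$ of a deterministic number.

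Let $h$ be the centered indicator of $\{|\xi^*|=L_k\}$, scaled so that $\E\xi^2h=1$. Then $\E\xi^2|h|=O(1)$ and $\E h^2\asymp(q_kL_k^4)^{-1}\le\log^{-3}n_k$. For Chebyshev polynomials $\eta=O(n^{-1/2})$, so at $n=n_k$ we have $\zeta=O(L_kn_k^{-1/2}+L_k^{-2})=o(1)$.

Lemma \ref{lemma:test} and Theorem \ref{thm:decomp} give $\Var N_{n_k}(\R)\ge cn_k\log^3n_k$. Thus the standardization of $N_{n_k}(\R)$ differs from a deterministic sequence by a term tending to zero in probability. It cannot converge to $\BN(0,1)$.
\end{proof}

\subsection{The doubling condition}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(iii)]
Let $\mu$ be the probability measure whose Jacobi matrix has zero diagonal and $\sa_j=1/2$, except that
$$\sa_j=\rho_k/2\quad\text{for }m_k<j\le m_k+D_k,\qquad\rho_k=1-2^{-k},\quad D_k=\lceil\log^2m_k\rceil.$$
The $m_k$ will increase rapidly. Since $\sa_j\le1/2$ and $\sa_j\to1/2$, the measure is regular with support $[-1,1]$. The sequence $(\sa_j)$ has bounded variation. By \cite{MNT}, it follows that $\mu$ is absolutely continuous on $(-1,1)$ with a positive continuous density, and that the $p_j$ are uniformly bounded on compact subsets.

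Fix $m_1,\dots,m_{k-1}$. Write $m,D,\rho$ for $m_k,D_k,\rho_k$, and let $m\to\infty$. Constants may depend on $k$ and the earlier blocks. The polynomials $p_0,\dots,p_m$ belong to the fixed measure with only $k-1$ blocks, which is absolutely continuous with a positive continuous density on $(-1,1)$. So $\E N_m(\R)\sim m/\sqrt3$ by \cite{LPX}. With $\mathcal U_i$ the Chebyshev polynomials of the second kind,
$$p_{m+i}(x)=\mathcal U_i(x/\rho)\,p_m(x)-\rho^{-1}\mathcal U_{i-1}(x/\rho)\,p_{m-1}(x),\qquad0\le i\le D.$$

On compact subsets of $(-\rho,\rho)$, this gives $p_{m+i}=O(1)$ and $p_{m+i}'=O(m)$. Since $D=o(m)$, the Kac--Rice density of $H_{m+D}$ there is asymptotic to that of $H_m$, namely $m\omega/\sqrt3$.

Now take a compact interval $A\subset\{\rho<|x|<1\}$. At each of the $(\nu(A)+o(1))m$ zeros $y\in A$ of $p_{m-1}$,
$$H_{m+D}(y)=H_{m-1}(y)+R(y)p_m(y),\qquad R(x)=\sum_{i=0}^D\xi_{m+i}\,\mathcal U_i(x/\rho).$$
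The function $p_m^2-2xp_mp_{m-1}+p_{m-1}^2$ is positive on $A$ and independent of large $m$, so $|p_m(y)|\ge c$. Also $\Var H_{m-1}(y)=O(m)$, whereas $\Var R(y)\ge e^{cD}$. Hence $H_{m+D}(y)$ has the sign of $R(y)p_m(y)$ with probability $1-o(1)$, uniformly in $y$.

The signs of $p_m(y)$ alternate, and $R$ has at most $D$ zeros. So $\E N_{m+D}(A)\ge(\nu(A)-o(1))m$. Combining the two regions,
$$\liminf_{m\to\infty}\frac{\E N_{m+D}(\R)}m\ge\frac{\nu([-\rho,\rho])}{\sqrt3}+1-\nu([-\rho,\rho])>\frac1{\sqrt3}.$$
Thus some $n\in(m,m+D]$ satisfies $\E N_n(\R)-\E N_{n-1}(\R)\ge cn/D$.

For $0\le s\le1$, let $F(s)$ be the expected number of real roots of $H_{n-1}+s\xi_np_n$. By \cite{EK}, $\pi F(s)$ is the length of the projection of the curve $(p_0,\dots,p_{n-1},sp_n)$ to the unit sphere. This length is at most $\pi F(0)$ plus the total variation of the latitude
$$\phi(x)=\arctan\frac{sp_n(x)}{\sqrt{K_{n-1}(x,x)}}.$$
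Let $s>0$. On $[-1,1]$ the recurrence gives $|\phi|\le Cs$, and $\phi$ takes each value at most $2n$ times. On each of the two remaining half-lines $\phi$ is monotone, because each $|p_j/p_n|$ decreases with $|x|$ by interlacing. Hence $F(s)\le F(0)+Csn+1$. Taking $s=c'/D$ with $c'$ small, we get $F(1)-F(s)\ge cn/(2D)$.

The density of $\BN(0,s^2)$ with respect to $\BN(0,1)$ is at most $1/s$. So Jensen's inequality gives $(F(1)-F(s))^2\le s^{-1}\Var N_n(\R)$. Therefore
$$\Var N_n(\R)\ge\frac{cn^2}{D^3}\ge\frac{n^2}{\log^7n}$$
once $m=m_k$ is large enough. Later blocks do not affect $p_0,\dots,p_n$, so the $m_k$ can be chosen one after another.
\end{proof}

\end{document}
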